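\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fS}{\mathfrak{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Optimal strong approximation for ternary quadratic forms over $\FF_q[t]$}
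\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a definite ternary quadratic form over $\FF_q[t]$ of squarefree level and discriminant $\Delta$, and let $fg$ be squarefree and prime to $\Delta$. For odd $q$ large in terms of $\varepsilon$, we prove that $F(x)=f$ has a solution in every locally admissible residue class modulo $g$ once $\deg f\geq(1+\varepsilon)(4\deg g+\deg\Delta)+40$, and we count the solutions with a power saving. The coefficients of $\deg g$ and $\deg\Delta$ are both optimal. The Riemann hypothesis gives only $8$ in place of $4$. The proof bounds the vanishing cycles of a family of affine intersections of quadrics. Its main ingredient is a compactification on which the family is locally trivial away from a set with small image in a hyperelliptic Jacobian.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
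Fix a power $q$ of an odd prime $p$, and put $\cO=\FF_q[t]$, $K=\FF_q(t)$, $K_\infty=\FF_q(\!(1/t)\!)$ and $|f|=q^{\deg f}$. Let $F(x)=x^{\intercal}Ax$ be a quadratic form over $\cO$ in $d$ variables with $\Delta=\det A\neq0$. For nonzero $f,g\in\cO$ and $\lambda\in\cO^d$, consider the system
\begin{equation}\label{maineq}
F(x)=f,\qquad x\equiv\lambda\bmod g,\qquad x\in\cO^d.
\end{equation}
Its \emph{local conditions} are solubility over every completion $\cO_\varpi$ and solubility of $F(x)=f$ over $K_\infty$.

Sardari and Zargar \cite{SZ} showed, under a mild restriction at the primes dividing $\Delta$, that for $d\geq5$ the local conditions suffice when $\deg f\geq(4+\varepsilon)\deg g+O_{\varepsilon,F}(1)$. For $d=4$ they obtained the exponent $6$ and conjectured the exponent $4$. Their method does not reach $d=3$. In that case a definite form has about $|f|^{1/2}$ solutions, and there are about $|g|^2$ admissible classes. The exponent $4$ would therefore mean that every class is hit as soon as the solutions slightly outnumber the classes. We prove that this is what happens.

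From now on $d=3$. We call $F$ \emph{definite} if it is anisotropic over $K_\infty$. It has \emph{squarefree level} if, for every prime $\varpi\mid\Delta$, it is equivalent over $\cO_\varpi$ to one of the diagonal forms
\begin{equation}\label{kinds}
\langle u_1,u_2,\varpi u_3\rangle\quad\text{(first kind)},\qquad
\langle u_1,\varpi u_2,\varpi u_3\rangle\quad\text{(second kind)},
\end{equation}
where the $u_i$ are units. This holds, for instance, if $\Delta$ is squarefree.

\begin{theorem}[Strong approximation]\label{strong}
There is an absolute constant $c$ with the following property. Let $0<\varepsilon\leq1$ and let $q>c^{1/\varepsilon}$ be odd. Let $F$ be a definite ternary form of squarefree level, let $fg$ be squarefree and prime to $\Delta$, and assume that \eqref{maineq} satisfies its local conditions. If
\[
\deg f\geq(1+\varepsilon)(4\deg g+\deg\Delta)+40,
\]
then \eqref{maineq} has a solution.
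\end{theorem}

The field $\FF_q$ stays fixed while $f$, $g$ and $F$ vary. The uniformity in $F$ has the following consequence for the orders that occur as endomorphism rings of supersingular Drinfeld modules of rank two.

\begin{corollary}\label{orders}
Let $q,\varepsilon$ be as above, and let $\mathcal B$ be the quaternion algebra over $K$ ramified exactly at a prime $\mathfrak p$ and at $\infty$. Let $f$ be squarefree, with $\mathfrak p$ inert and $\infty$ not split in $K(\sqrt{-f})$. If $\deg f\geq(2+2\varepsilon)\deg\mathfrak p+40$, then every maximal $\cO$-order of $\mathcal B$ contains a square root of $-f$.
\end{corollary}
\begin{proof}
Let $F$ be the reduced norm on the trace zero elements of the order. It is definite, unimodular away from $\mathfrak p$, and of the second kind at $\mathfrak p$. Thus $\deg\Delta=2\deg\mathfrak p$. A unimodular ternary form over $\cO_\varpi$ represents every element of $\cO_\varpi$. At $\mathfrak p$ and $\infty$ the local quadratic field embeds in the division algebra, and at $\mathfrak p$ its integers land in the unique maximal order. Now apply Theorem~\ref{strong} with $g=1$.
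\end{proof}

\begin{remark}
Our proof needs $q$ to be large and $fg$ to be squarefree. It does not treat high prime powers $g$ or shrinking caps at $\infty$, and it does not settle the conjecture of \cite{SZ} for $d=4$, which is posed for every odd $q$.
\end{remark}

\subsection{Method of proof}
We deduce Theorem~\ref{strong} from an asymptotic formula. Since $F$ is definite, $\{x\in K_\infty^3:|F(x)|\leq|f|\}$ is a lattice, and on it $F/f$ has one of the shapes \eqref{kinds} with $1/t$ in place of $\varpi$. So $\infty$ is also of the first or second kind. Let $\omega$ be the number of places of the second kind, and let $\Sigma$ consist of $\infty$ and the primes dividing $g\Delta$.

Let $\chi$ be the character of $K(\sqrt{-f\Delta})/K$, and put $L(T,\chi)=\prod_v(1-\chi(v)T^{\deg v})^{-1}$, the product being over all places. For $v\in\Sigma$ define a sign $\epsilon_v$ as follows. It is the quadratic residue symbol of $-u_1u_2$ for the first kind, that of $-u_2u_3$ for the second kind, and $\chi(v)$ for $v\mid g$. Put
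\[
D=\Big\lceil\frac{\deg f-\deg\Delta}{2}\Big\rceil+1-2\deg g,\qquad
\fS=(1-q^{-1})(1-q^{-2})L(q^{-1},\chi)\prod_{v\in\Sigma}(1+\epsilon_vq^{-\deg v})^{-1}.
\]

\begin{theorem}\label{mainthm}
Let $q$ be any power of an odd prime $p$. Let $F$ be a definite ternary form of squarefree level, let $fg$ be squarefree and prime to $\Delta$, and assume the local conditions. If $D\geq8$, then the number of solutions of \eqref{maineq} is
\[
2^{\omega}\,\fS\,q^{D}+O\Big(32^{\deg f}\,q^{\frac{p}{2p-2}D+\frac52}\Big),
\]
with an absolute implied constant.
\end{theorem}

The main term does not depend on $\lambda$. The exponent $p/(2p-2)$ is at most $3/4$, and it tends to $1/2$ as $p$ grows. Neither coefficient in Theorem~\ref{strong} can be lowered.

\begin{proposition}\label{optimality}
\begin{enumerate}[(i)]
\item Fix $q$, $\varepsilon>0$ and a definite $F$. Let $g$ be a prime of large degree, and let $f$ be locally represented by $F$ and prime to $g$, with $\deg f\leq(4-\varepsilon)\deg g$. Then for some $\lambda$ the system \eqref{maineq} satisfies its local conditions and has no solution.
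\item There are definite forms with irreducible $\Delta$ of arbitrarily large degree that fail to represent a locally represented squarefree $f$ of degree $\deg\Delta-1$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Diagonalize $F$ over $K$, fix one coordinate, and apply the divisor bound to the remaining binary form. This shows that $F(x)=f$ has $O_{F,\eta}(|f|^{1/2+\eta})$ solutions for every $\eta>0$. There are at least $|g|^2-|g|$ solutions modulo $g$, and each lifts to $\cO_g$.

(ii) Take $F=x_1^2-c_0x_2^2+\varpi x_3^2$, where $c_0\in\FF_q$ is a non-square and $\varpi$ is a prime of odd degree at least $5$. Let $f$ be a product of two primes of degrees $1$ and $\deg\varpi-2$. Then $f$ is locally represented. A global solution must have $x_3=0$, but $f$ is not a norm from $\FF_{q^2}[t]$.
\end{proof}

The solutions of \eqref{maineq} are the $\FF_q$-points of $2^\omega$ affine varieties of dimension $D$. We move each of them in a family by changing $f$, and show that cohomology in degrees above $pD/(p-1)+5$ is locally constant in the family. A mean square estimate then identifies its contribution with the main term.

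The difficulty is at infinity, where the projective closure can be singular along whole components. We do not resolve these singularities. Instead we show that they rarely change with $f$. This takes three steps. First, we blow up the boundary along the finitely many isotropic lines of unusually large degree. Second, we extend boundary solutions to nearby $f$ by gluing local rotations and local changes of the variable $t$. Third, we show that the points where the gluing is obstructed have small image under Gauss's map $x\mapsto[x^\perp]$ to the Jacobian. The singular points of the affine variety are then controlled by their limits at infinity.

\subsection{Comparison with other results}
Over $\mathbb Z$, the exponent $4$ for $d\geq5$ is due to Sardari \cite{Sar}. For $d=3$ and a fixed modulus, equidistribution goes back to Linnik, Duke \cite{Duke} and Duke--Schulze-Pillot \cite{DSP}. Ellenberg, Michel and Venkatesh \cite{EMV} proved, for sums of three squares and squarefree $f\equiv\pm1\bmod5$, that \emph{almost all} classes lift when $g\leq f^{1/4-\varepsilon}$ is prime to $30$. They suggest that \emph{all} classes do. Theorem~\ref{strong} is the function field form of that statement for squarefree $g$.

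The archimedean counterpart is the covering radius conjecture of Bourgain, Rudnick and Sarnak \cite{BRS}; see also \cite{HR}. Under the Lindel\"of hypothesis they obtain the analogue of the exponent $8$. This is the limit of estimating Weyl sums one at a time, since there are about $|g|^2$ of them, each of size about $|f|^{1/4}$, against a main term $|f|^{1/2}$. In the setting of Corollary~\ref{orders} the same count leads to the exponent $4$ rather than $2$.

Over function fields, Altu\u g and Tsimerman \cite{AT} proved the error term $O_{F,\varepsilon}(|f|^{1/4+\varepsilon})$ for a fixed definite ternary form. El-Guindy, Masri, Papanikolas and Zeng \cite{EMPZ} treated supersingular reduction of CM Drinfeld modules, and Saettone \cite{Sae} treated Duke's theorem over general curves. These works rest on the Riemann hypothesis for automorphic $L$-functions.

Shende and Tsimerman \cite{ST} approached such equidistribution problems through the cohomology of subvarieties of hyperelliptic Jacobians. The use of vanishing cycles to count points on singular complete intersections is due to Katz, in the appendix to \cite{Hoo}. Our overall plan, which combines vanishing cycles with exponential bounds for Betti numbers over a fixed large field, follows Sawin's work on short intervals and progressions \cite{Saw1,Saw2}.

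\subsection{Outline of the paper}
Section~\ref{family} introduces the family, and Section~\ref{compact} compactifies it. Section~\ref{trivial} gives a criterion for local triviality at the boundary, which Section~\ref{vanishing} turns into a bound for the vanishing cycles. Section~\ref{mainterm} computes the main term on average. The theorems are proved in Section~\ref{finalproof}.

\subsection{Summary of notations}
\begin{itemize}
\item $B$ is the symmetric bilinear form with $B(x,x)=F(x)$, and $V=K^3$.
\item $v$ is a closed point of $\PP^1$, $\cO_v$ is its completed local ring, and $\pi$ is a uniformizer.
\item A vector bundle $\Lambda$ on $\PP^1$ is identified with the collection of its completions $\Lambda_v$, which are lattices in its completed generic fibre. We write $H^i(\Lambda)$ for $H^i(\PP^1,\Lambda)$ and $h^i$ for its dimension.
\item $\ell\neq p$ is a prime, and we fix an isomorphism $\Ql\cong\mathbb C$.
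\end{itemize}

\section{A family of affine quadrics}\label{family}
The hypotheses of Theorem~\ref{mainthm} are in force from now on. We first absorb the congruence into a vector bundle.

\begin{lemma}\label{setup}
There are a bundle $\Lambda$ with generic fibre $V$, a line bundle $\cN\subset K$ of some degree $n$, and $2^\omega$ vectors $x_*\in V$ with the following properties.
\begin{enumerate}[(i)]
\item The cosets $x_*+H^0(\Lambda)$ are disjoint. The solutions of \eqref{maineq} are the vectors in these cosets with $F(x)=f$.
\item Each $G(y)=F(x_*+y)-f$ has integral coefficients as a map $\Lambda_v\to\cN_v$. Its quadratic part is unimodular for $v\notin\Sigma$. For $v\in\Sigma$, in suitable affine coordinates,
\[
G=Q(a,c)+u\pi^\nu b^2+\beta b+\gamma .
\]
Here $u$ is a unit, and $Q$ is unimodular and is isotropic exactly when $\epsilon_v=1$. Either $\beta$ is a unit and $\nu\in\{1,2\}$, or $\beta=0$, $\nu=1$ and $\gamma$ is a unit.
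\item We have $\deg\Lambda=n+D-2$ and $n+\omega\leq\deg f$, and $\Lambda$ is a sum of line bundles of degree at least $D-2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $\Lambda_v=\cO_v^3$ and $\cN_v=\cO_v$ at the finite places, and with $\{|F(x)|\leq|f|\}$ and $f\cO_\infty$ at $\infty$. The determinant of $F$ vanishes at $\infty$ to order $\iota\in\{1,2\}$, so $3\deg f-2\deg\Lambda=\deg\Delta+\iota$. Hence $\deg\Lambda-\deg\cN+2=D+2\deg g$ for this initial choice. We now modify it.

At a place of the second kind, the local condition gives a solution $x_v$ on the first coordinate axis. Replace $\Lambda_v$ by $\{x_1\equiv0\bmod\pi\}$ and $\cN_v$ by $\pi\cN_v$. Every local solution lies in exactly one of the two cosets $\pm x_v+\Lambda_v$. This step does not change $\deg\Lambda-\deg\cN$.

At $v\mid g$, choose a local solution $x_v\equiv\lambda$ and write $\cO_v^3=\cO_vx_v\perp\Lambda'$. If $(1+\pi b)x_v+\pi w$ with $w\in\Lambda'$ is a solution, then $\pi\mid b$. So all local solutions lie in $x_v+\Lambda_v$, where $\Lambda_v=\pi^2\cO_vx_v\oplus\pi\Lambda'$. Take $\cN_v=\pi^2\cO_v$. This lowers $\deg\Lambda-\deg\cN$ by $2\deg v$.

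Expanding $F$ on these cosets gives (ii). By anisotropy, every line subbundle of $\Lambda$ has degree at most $n/2$. Hence the smallest summand of $\Lambda$ has degree at least $\deg\Lambda-n=D-2$, which proves (iii). In particular $H^1(\Lambda)=0$, so each choice of local cosets has a global representative $x_*$.
\end{proof}

Fix one $x_*$. The determinant of $F$ on $\Lambda$ has divisor of degree
\[
m=3n-2\deg\Lambda=n-2D+4,\qquad \deg\Sigma\leq m\leq n .
\]
Let $\cA$ be the affine space $H^0(\cN)$, of dimension $n+1$. We regard $G$ as a morphism from the affine space $H^0(\Lambda)$, of dimension $n+1+D$, to $\cA$. For $h\in\cA$ put $X_h=G^{-1}(h)$ and $f_h=f+h$. Our task is to count $X_0(\FF_q)$.

The homogenization of $G-h$ is the quadratic form
\[
G_h(y,z)=F(x)-z^2f_h,\qquad x=y+zx_*,
\]
on $\Lambda\oplus\cO_{\PP^1}$. Its determinant $\delta_h=-f_h\det F$ is a section of the square of a line bundle, and has degree $n+m$. Let $\cA^\circ\subset\cA$ be the open set where $\delta_h$ is nonzero with simple zeros. It contains $0$ by Lemma~\ref{setup}(ii), because $f$ is squarefree. For $h\in\cA^\circ$, adjoining $\sqrt{\delta_h}$ gives a smooth geometrically connected double cover $\kappa:C_h\to\PP^1$.

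\section{A compactification}\label{compact}
In Sections~\ref{compact}--\ref{vanishing} we extend scalars to $k=\overline{\FF}_q$ and keep the same notation. Fix $h\in\cA^\circ(k)$.

\subsection{Local models}
\begin{lemma}\label{models}
At each $v$ one can choose $\pi$, a generator of $\cN_v$, and linear coordinates $(a,b,c,z)$ on $\Lambda_v\oplus\cO_v$, the last being the given $z$, in which $G_h$ is one of
\[
\begin{array}{llll}
\mathrm{(I)}& b^2-ac-z^2,\qquad&\mathrm{(II)}& b^2-ac-\pi z^2,\\
\mathrm{(III)}& \pi b^2-ac-z^2,\qquad&\mathrm{(IV)}& \pi^\nu b^2-ac+2bz\quad(\nu=1,2).
\end{array}
\]
Given an isotropic line subbundle $e\subset\Lambda$, one can also arrange that $e$ is the $a$-axis and that $e^\perp\subset\Lambda$ is $\{c=0\}$, provided one allows the further model
\[
\mathrm{(V)}\quad b^2-c^2-a(z+\pi c).
\]
\end{lemma}
\begin{proof}
The reduction of $F$ has rank at least $2$, so we can split off a hyperbolic plane contained in $\Lambda_v$. This leaves $\pi^\nu b^2+\beta bz+\gamma z^2$ with $\nu\leq2$, and its discriminant vanishes to order at most one. If $\nu=0$ or $\pi\mid\beta$, completing the square gives (I), (II) or (III) up to units. Otherwise Hensel's lemma removes $\gamma$ and gives (IV). Units are squares, and they are removed by rescaling $a,b,c$ and the generator of $\cN_v$.

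If $B(e,\Lambda_v)=\cN_v$, we choose the hyperbolic plane to contain $e$. Otherwise $e$ is spanned by a vector $(a,1,c)$ with $\pi\mid a$, $\pi\mid c$ and $ac=\pi^\nu$. So we are in (IV) with $\nu=2$, and after rescaling $a$ and $c$ we may assume that $e$ is spanned by $(\pi,1,\pi)$. The substitution $a=\pi b-c'-b'$, $c=\pi b-c'+b'$, $b=-a'/2$ gives (V).
\end{proof}

Let $Z_e$ be the set of points where (V) is needed. The map $\Lambda\to e^{-1}\otimes\cN$ given by $B$ has kernel $e^\perp$ and image $e^{-1}\otimes\cN(-Z_e)$. Therefore
\begin{equation}\label{degperp}
\deg(e^\perp/e)=D-2+\#Z_e .
\end{equation}
Call $e$ \emph{exceptional} if $\deg e\geq D$.

\begin{lemma}\label{finite}
There are finitely many exceptional lines.
\end{lemma}
\begin{proof}
Their degrees are bounded. Fix the degree and a set $Z\subset\Sigma$, and consider the finite type scheme of isotropic line subbundles of that degree whose fibre at each $v\in Z$ is the radical of $F\bmod\pi$. At a point $e$ with $Z_e=Z$, its tangent space is $H^0(e^{-1}\otimes(e^\perp/e)(-Z))$. By \eqref{degperp} this line bundle has degree $D-2-\deg e<0$, so $e$ is an isolated point.
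\end{proof}

\subsection{Blowing up the exceptional lines}
Let $U=H^0(\Lambda)\oplus k$, with elements $u=(y,z)$. For an exceptional line $e$, choose a decomposition $U=U_+\oplus U_0\oplus U_-$ with
\[
U_+=H^0(e),\qquad U_+\oplus U_0=\{u:x(u)\perp e\}.
\]
The subspaces $\PP(U_+)\subset\PP(U)$ are disjoint for different $e$. Let $P$ be the weighted blow-up of $\PP(U)$ along all of them, with weight $1$ on $U_0$ and weight $2$ on $U_-$.

Near the divisor over $\PP(U_+)$, the variety $P$ is the quotient of the \emph{exceptional chart}
\[
\{(u_+,u_0,u_-,\zeta):u_+\neq0,\ (u_0,u_-)\neq0\},\qquad u=\zeta^{-1}u_++u_0+\zeta u_-,
\]
by $\mathbb G_m^2$. One factor scales $(u_+,u_0,u_-)$, and the other acts by $(\mu u_+,u_0,\mu^{-1}u_-,\mu\zeta)$. The divisor is $\zeta=0$. Away from these divisors we use the \emph{ordinary chart} $U\setminus\bigcup_eU_+$, on which we set $\zeta=1$.

In an exceptional chart $G_h(u)$ is a polynomial in $\zeta$. As $h$ varies, the equations $G_h(u)=0$ define a closed subscheme $\overline\cX\subset P\times\cA^\circ$, proper over $\cA^\circ$, with fibres $\overline X_h$. Its open subset $\zeta z\neq0$ is $\cX=G^{-1}(\cA^\circ)$. We call the complement of $\cX$ the \emph{boundary}.

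\begin{lemma}\label{nonzero}
At a point of $\overline X_h$ with $\zeta=0$ we have $u_0\neq0$ and $u_-\neq0$. In particular, $\mathbb G_m^2$ acts freely there, and the charts are smooth over $\overline\cX$.
\end{lemma}
\begin{proof}
Write $x_i=x(u_i)$. At $\zeta=0$ the equation is
\begin{equation}\label{graded}
F(x_0)+2B(x_+,x_-)=z(u_0)^2f_h .
\end{equation}
If $u_0=0$, then $x_-\perp e$, so $u_-=0$, which is excluded.

Suppose that $u_-=0$. If $z(u_0)\neq0$, then $x_0^\perp$ is a nondegenerate plane containing $e$. This makes $-f_h\det F$ a square, which it is not. If $z(u_0)=0$, then $x_0$ is an isotropic vector of $e^\perp$, so it lies in $e$ and $u_0=0$. This is again excluded.
\end{proof}

On an exceptional chart we replace $\Lambda$ by the family of bundles
\[
\Lambda_\zeta=\zeta^{-1}e[\zeta]+e^\perp[\zeta]+\zeta\Lambda[\zeta]\subset\Lambda[\zeta^{\pm1}],
\]
on which $F$ is regular. Its fibre at $\zeta=0$ is $\Lambda_0=e\oplus(e^\perp/e)\oplus(\Lambda/e^\perp)$. All three summands have vanishing $H^1$. So $H^0(\Lambda_\zeta)$ is free, commutes with base change, and acts on the coordinates $(u_+,u_0,u_-)$ by translations that preserve $z$. On the ordinary chart we put $\Lambda_\zeta=\Lambda$.

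On the ordinary chart we use the models (I)--(IV). On an exceptional chart we use the models adapted to $e$, and take $(\zeta a,b,\zeta^{-1}c)$ as new coordinates, again called $(a,b,c)$.

These new coordinates are regular on the chart. Indeed, the condition $x(u)\perp e$ reads $c=0$ in (I)--(IV). In (V) it reads $z+\pi c=0$, which forces $z=c=0$ because $z$ is a constant. The last remark also shows that if $Z_e\neq\emptyset$, then $z=\zeta z'$ with $z'=z(u_-)$. In every other chart we put $z'=z$. The models (I)--(IV) are unchanged by the rescaling, while (V) becomes
\[
\mathrm{(V)}\quad b^2-\zeta^2c^2-a(z'+\pi c).
\]
We regard $x=x(u)$ as a rational section of $\Lambda_\zeta$. Completing the square gives the following table. Its last column is used in the next section.
\[
\begin{array}{c|c|c|c}
 & x & f_h & (\mu_1,\mu_2,\mu_3)\\ \hline
\mathrm{(I)} & (a,b,c) & 1 & \\
\mathrm{(II)} & (a,b,c) & \pi & (-\frac12,-\frac12,-\frac12)\\
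\mathrm{(III)} & (a,b,c) & 1 & (0,\frac12,0)\\
\mathrm{(IV)} & (a,\ b+z\pi^{-\nu},\ c) & \pi^{-\nu} & (\frac\nu2,\nu,\frac\nu2)\\
\mathrm{(V)} & (a-2\zeta^2z'\pi^{-2},\ b,\ c+z'\pi^{-1}) & \pi^{-2} & (2,1,1)
\end{array}
\]
The purpose of the blow-up is the following bound.

\begin{lemma}\label{fewzeros}
At a boundary point of $\overline X_h$ with $z'=0$, the vector $x$ is a nonzero isotropic section of $\Lambda_\zeta$, and its divisor of zeros has degree at most $D-1$.
\end{lemma}
\begin{proof}
On the ordinary chart, the line spanned by $x$ is not exceptional, and this is the assertion. Suppose that $\zeta=0$. By Lemma~\ref{nonzero} and \eqref{graded}, the component of $x$ in $H^0(e^\perp/e)$ is nonzero. At $v\in Z_e$ we have $b^2=\pi ac$, so this component vanishes to higher order than $x$ does. By \eqref{degperp}, $x$ has at most $D-2$ zeros.
\end{proof}

\section{Local triviality at the boundary}\label{trivial}
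At each $v$, use the chosen generator of $\cN_v$ to define operators
\[
\theta_{w,w'}(x)=B(x,w)w'-B(x,w')w,\qquad
E_v=\begin{cases}d/d\pi&\text{in (I)},\\ \pi\,d/d\pi+\diag(\mu_1,\mu_2,\mu_3)&\text{in (II)--(V)},\end{cases}
\]
where $w,w'\in\Lambda_{\zeta,v}$. The table shows that $E_v$ is a derivation compatible with the form $F/f_h$, and that it kills the multiples of $z$ and $z'$ appearing in $x$.

For a point of a chart of $\overline X_h$, let $\cT_{x,v}$ be the $\cO_v$-span of $E_vx$ and the vectors $\theta_{w,w'}(x)$. It is contained in $x^\perp\cap\Lambda_{\zeta,v}$. If $B(x,\Lambda_{\zeta,v})=\pi^j\cO_v$, then
\begin{equation}\label{koszul}
\text{the $\theta_{w,w'}(x)$ span }\pi^j(x^\perp\cap\Lambda_{\zeta,v}).
\end{equation}
So the $\cT_{x,v}$ form a rank two bundle $\cT_x$. We call the point \emph{obstructed} if $H^1(\cT_x)\neq0$. This depends only on its image in $\overline X_h$, because the tori act diagonally in the models.

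\begin{proposition}\label{product}
Near an unobstructed point of $\overline X_h$, in a chart, the pair $(\overline\cX,\cX)$ is \'etale locally isomorphic over $\cA^\circ$ to $(\overline X_h,X_h)\times\cA^\circ$.
\end{proposition}

\begin{proposition}\label{obstructed}
\begin{enumerate}[(i)]
\item In an exceptional chart of $\overline X_h$, the obstructed points with $\zeta=0$ form a closed set.
\item At an obstructed boundary point with $z'=0$, the section $x$ vanishes at no more than $D/(p-1)$ distinct points of type \textup{(I)}.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{product}]
Let $R$ be the completed local ring of the chart of $\overline X_h$ at the point. Write $x$ for the universal vector over $R$ and $\bar x$ for its reduction. Let $R'=R[[h_0,\dots,h_n]]$, with maximal ideal $\fm$, and put $I=(h_0,\dots,h_n)$. Let $h'\in H^0(\cN)\otimes I$ be the section with coordinates $h_i$. We shall find $\eta\in H^0(\Lambda_\zeta)\otimes I$ with
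\begin{equation}\label{deform}
F(x+\eta)=z^2(f_h+h'),\quad\text{that is,}\quad 2B(x,\eta)+F(\eta)=z^2h'.
\end{equation}

\emph{Local solutions.} Fix $v$, work over $R'[[\pi]]$, and apply the following three operations to $x$ in turn.
\begin{enumerate}[(a)]
\item Apply the isometry $(1+\theta/2)(1-\theta/2)^{-1}$. Here $\theta$ is a combination, with coefficients in $I[[\pi]]$, of the three operators $\theta_{w,w'}$ attached to pairs of basis vectors.
\item Choose $\sigma\in I[[\pi]]$. In (I), substitute $\pi+\sigma$ for $\pi$. In (II)--(V), substitute $(1+\sigma)\pi$ for $\pi$, and multiply the $i$th coordinate by $(1+\sigma)^{\mu_i}$.
\item In (II), substitute $\pi+h'$ for $\pi$. In the other models, multiply by $(1+h'/f_h)^{1/2}$.
\end{enumerate}
Operations (a) and (b) preserve the equation $F(x)=z^2f_h$, and (c) replaces $f_h$ by $f_h+h'$. Each of them moves $x$ by an integral vector that vanishes modulo $I$. For (a) this holds because $B(x,\Lambda_{\zeta,v})$ is integral, and for (b) and (c) it is read from the table.

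We obtain local solutions $\eta=\Phi_v(\theta,\sigma)$ of \eqref{deform}. Let $J\subset I$ be an ideal, and change $(\theta,\sigma)$ by $(\theta',\sigma')$ with coefficients in $J$. By Taylor's formula, $\Phi_v$ changes by $\theta'\bar x+\sigma'E_v\bar x$ modulo $\fm J$. So we can change $\Phi_v$ by any element of $\cT_{\bar x,v}\otimes J/\fm J$.

\emph{Gluing.} Let $S_0\subset\PP^1$ be a nonempty finite set outside which $B(\bar x,\cdot):\Lambda_\zeta\to\cN$ is surjective. Outside $S_0$, its kernel is $\cT_{\bar x}$ by \eqref{koszul}. Put $J_r=\fm^rI$. We construct compatible global solutions $\eta_r$ modulo $J_r$, each of the form $\Phi_v(\theta_v,\sigma_v)$ at every $v\in S_0$. Take $\eta_0=0$.

Given $\eta_r$, surjectivity lets us lift it to a solution $\eta'$ modulo $J_{r+1}$ on the affine curve $\PP^1\setminus S_0$. Since $\eta'$ and $\Phi_v(\theta_v,\sigma_v)$ both solve \eqref{deform}, their difference lies in $\cT_{\bar x,v}[1/\pi]\otimes J_r/J_{r+1}$. The vanishing of $H^1(\cT_{\bar x})$ says that
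\[
\bigoplus_{v\in S_0}\cT_{\bar x,v}[1/\pi]=\cT_{\bar x}(\PP^1\setminus S_0)+\bigoplus_{v\in S_0}\cT_{\bar x,v}.
\]
So we can adjust $\eta'$ and the pairs $(\theta_v,\sigma_v)$ to make all the differences vanish. Then $\eta'$ has no poles, and we take it as $\eta_{r+1}$. Since $H^0(\Lambda_\zeta)$ is free of finite rank and commutes with base change, the $\eta_r$ converge to a solution $\eta$ of \eqref{deform}.

\emph{Algebraization.} The solution $x+\eta$ gives a map from the completed local ring of the chart of $\overline\cX$ to $R'$. It is a map of $k[[h_0,\dots,h_n]]$-algebras, it preserves $\zeta z$, and it is the identity modulo $I$. By completeness it is surjective. It is injective by Nakayama's lemma, because $R'$ is flat over $k[[h_0,\dots,h_n]]$. By Artin approximation \cite[Corollary 2.6]{Artin}, points of finite type schemes over $\cA^\circ\times\mathbb A^1$ with isomorphic completed local rings over this base have a common \'etale neighbourhood. We apply this with $\zeta z$ as the map to $\mathbb A^1$.
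\end{proof}

\begin{proof}[Proof of Proposition~\ref{obstructed}]
(i) Let $V_0$ be the generic fibre of $\Lambda_0$. Choose a derivation $\nabla$ of $V_0$ over $d/dt$ that is compatible with $F/f_h$. The operators $\theta_{w,w'}$ and $E_v$ span a lattice in the completion of the four-dimensional space $\mathfrak{so}(V_0)\oplus K\nabla$. For almost all $v$ this lattice is $\mathfrak{so}(\Lambda_{0,v})\oplus\cO_v\nabla$. So these lattices form a bundle $\mathfrak h$ that does not depend on $x$.

The bundle $\cT_x$ is the image of the evaluation map $\mathrm{ev}_x:\mathfrak h\to V_0$, which has generic rank two. By Serre duality, $H^1(\cT_x)\neq0$ if and only if there is a nonzero $\phi\in\operatorname{Hom}(\mathfrak h,\Omega^1_{\PP^1})$ such that $(\mathrm{ev}_x,\phi)$ has generic rank at most two. This is a closed condition on $(x,[\phi])$, and $[\phi]$ ranges over a projective space.

(ii) Let $S=\sum s_v\,v$ be the divisor of zeros of $x$, and let $\tilde e\subset\Lambda_\zeta$ be the line subbundle spanned by $x$. Locally write $x=\pi^{s_v}x_1$. Let $Z$ be the set of $v$ at which $B(x_1,\cdot)$ is not surjective. At $v\in Z$ there are two possibilities:
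\begin{itemize}
\item the model is (IV) with $\nu=2$, and $x_1\equiv(0,*,0)\bmod\pi$;
\item the model is (V), $F=b^2-\pi ac$, and $x_1\equiv(*,0,0)$ or $(0,0,*)\bmod\pi$.
\end{itemize}
In both cases $B(x_1,\Lambda_{\zeta,v})=\pi\cO_v$, and $x_1\bmod\pi$ is an eigenvector of $\diag(\mu_i)$ with eigenvalue $\mu(v)\in\{1,2\}$.

By \eqref{koszul}, $\cT_x$ contains $\tilde e^\perp(-S-Z)$. As in \eqref{degperp}, $\tilde e^\perp/\tilde e$ has degree $D-2+\#Z$. So by Lemma~\ref{fewzeros}, the image of $\cT_x$ in $\tilde e^\perp/\tilde e$ has degree at least $D-2-\deg S\geq-1$. At an obstructed point we must therefore have $\deg(\cT_x\cap\tilde e)\leq-2$.

We already know that $\cT_x\cap\tilde e$ contains $\cO_{\PP^1}(-Z)x$, and the operators $E_v$ enlarge this subsheaf. Let $S'$ be the set of points of type (I) with $p\nmid s_v$. At such a point $E_vx-s_vx/\pi\in\pi^{s_v}\tilde e^\perp$, so $x/\pi\in\cT_{x,v}$. At $v\in Z$ we have $E_vx-(s_v+\mu(v))x\in\pi^{s_v+1}\tilde e^\perp$. So $x\in\cT_{x,v}$ unless $v$ lies in $Z'=\{v\in Z:p\mid s_v+\mu(v)\}$.

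Thus $\cT_x\cap\tilde e\supset\cO_{\PP^1}(S'-Z')x$, and hence $\#Z'\geq\#S'$. Let $S''$ be the set of remaining zeros of type (I). We have $s_v\geq p-2$ on $Z'$ and $s_v\geq p$ on $S''$. Therefore
\[
D\geq\deg S\geq\#S'+(p-2)\#Z'+p\,\#S''\geq(p-1)(\#S'+\#S'').\qedhere
\]
\end{proof}

\section{Bounds on the vanishing cycles}\label{vanishing}
Put $W=\frac{pD}{p-1}+5$. This section proves the following.

\begin{proposition}\label{lisse}
For $i>W$, the sheaf $R^iG_!\Ql$ is lisse on $\cA^\circ$.
\end{proposition}

Proposition~\ref{obstructed} restricts the zeros of an obstructed $x$, but it says nothing about the line that $x$ spans. We therefore pass to the Jacobian, where this line is forgotten.

\subsection{Gauss's map}
At a point of $X_h$, the models show that $B(x,\cdot):\Lambda\to\cN$ is surjective. Its kernel $T_x$ is a rank two bundle, and $F|_{T_x}$ has discriminant $\delta_h$ under the identification $\det T_x=\det\Lambda\otimes\cN^{-1}$. So the divisor of isotropic lines in $\PP(T_x)$ is identified with $C_h$. The tautological bundle restricts on it to a line bundle $L_x\subset\kappa^*T_x$, and $T_x^\vee=\kappa_*L_x^{-1}$.

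This is Gauss's correspondence between binary forms and line bundles, and it works over any base \cite{Wood}. It gives a morphism
\[
\varphi:\cX\to\cJ,\qquad x\mapsto L_x,
\]
where $\cJ$ is a component of the relative Picard scheme of the curves $C_h$. The scheme $\cJ$ is projective over $\cA^\circ$.

\begin{lemma}\label{fibres}
The fibres of $\varphi$ have dimension at most $2$.
\end{lemma}
\begin{proof}
An isomorphism $L_{x'}\cong L_x$ gives an isomorphism $T_{x'}\cong T_x$ that preserves the divisors of isotropic lines. It multiplies $F$ by a constant, which we may scale to $1$. Extend it to an isometry $\iota$ of $V$ with $\iota x'=x$.

The pair $(x,T_x)$ determines $\Lambda$ up to finitely many choices. Indeed, $\Lambda_v$ equals $T_{x,v}\perp\cO_vx$ in (I) and (III), and it equals $T_{x,v}\perp\cO_v\pi^\nu x$ in (IV). In (II) it is one of the two unimodular lattices containing $T_{x,v}\perp\cO_vx$. So for fixed $x$ there are finitely many possibilities for $\iota\Lambda$. Hence the fibre lies in finitely many orbits of $\operatorname{Aut}(\Lambda,F)$.

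The Lie algebra of this group consists of the global skew endomorphisms $\theta$ of $\Lambda$, and it is defined over $\FF_q$. On it, $\tr\theta^2$ is a quadratic form with constant values. This form is anisotropic over $\FF_q$, because the trace form on $\mathfrak{so}(V)$ is similar to $F$. So the Lie algebra has dimension at most $2$.
\end{proof}

Let $\Gamma\subset\overline\cX\times_{\cA^\circ}\cJ$ be the closure of the graph of $\varphi$. We write $\varphi$ also for the projection $\Gamma\to\cJ$.

\begin{lemma}\label{limits}
The projection $\Gamma\to\overline\cX$ is finite. If a point of $\Gamma$ lies over a boundary point with $z=0$, then its image in $\cJ$ is $\kappa^*\cO_{\PP^1}(j)(-E)$, where $E$ is an effective divisor supported over $\Sigma$ and the zeros of $x$. The integers $j$ and $\deg E$ are bounded independently of the point.
\end{lemma}
\begin{proof}
Reach the given point of $\Gamma$ by a trait $\operatorname{Spec}R$, with $R\cong k[[s]]$ and generic point in $\cX$, and lift the trait to a chart. Let $C_R$ be the corresponding curve, which is a regular surface. The bundle $L_x$ on its generic fibre extends to a saturated, hence invertible, subsheaf $L\subset\kappa^*\Lambda_\zeta$. The restriction $\bar L$ to the special fibre is the limit point in $\cJ$. It maps nontrivially to an isotropic line in $\kappa^*\bar x^\perp$, where $\bar x$ is the reduction of $x$.

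Away from $\Sigma$ and the zeros of $\bar x$, the sheaf $x^\perp$ is a rank two subbundle of a unimodular bundle. There its divisor of isotropic lines is finite over $\PP^1_R$. Since $C_R$ is normal, it maps to this divisor over the same open set, so $L$ is a subbundle there. Thus $\bar L$ differs from its saturation by an effective divisor $E$ with the stated support.

There are at most two isotropic lines in $\kappa^*\bar x^\perp$. If $z=0$, the only one is spanned by $\bar x$, and it is a pullback from $\PP^1$. The degrees of line subbundles of $\Lambda_\zeta$ are bounded above, and $\deg\bar L$ is fixed. This proves the assertions about $j$ and $E$. It also shows that the proper map $\Gamma\to\overline\cX$ has finite fibres.
\end{proof}

\subsection{The bad locus}
Call a point of $\overline X_h$ \emph{bad} if it is an obstructed boundary point, or a point of $X_h$ at which $G$ is not smooth. We use the same word for the points of $\Gamma_h$ above them.

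\begin{lemma}\label{bad}
The image in $\cJ_h$ of the bad points lies in a closed set of dimension at most $D/(p-1)+2$.
\end{lemma}
\begin{proof}
We use the following observation twice. Let $Y_0\subset Y\subset\Gamma_h$ be closed, and suppose that $\varphi$ contracts every complete curve in $Y\setminus Y_0$. Then, with the convention $\dim\emptyset=-1$,
\begin{equation}\label{curves}
\dim\varphi(Y)\leq\dim\varphi(Y_0)+1 .
\end{equation}
Otherwise, hyperplane sections would give a complete curve in $\varphi(Y)$ missing $\varphi(Y_0)$. This curve is the image of a complete curve in $Y\setminus Y_0$, a contradiction.

First consider the bad boundary points with $z'=0$. By Proposition~\ref{obstructed}(ii), the divisor $E$ of Lemma~\ref{limits} is supported over a fixed finite set and at most $D/(p-1)$ further points. So the image of these points has dimension at most $D/(p-1)$.

The remaining boundary points have $\zeta=0$. For each exceptional line $e$, let $Y$ be the set of bad points with $\zeta=0$, which is closed by Proposition~\ref{obstructed}(i). Let $Y_0=Y\cap\{z'=0\}$, and consider a complete curve in $Y\setminus Y_0$.

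If $Z_e\neq\emptyset$, then $z=0$ on the curve, and the regular function $u_-/z'$ is constant on it. So the zeros of $x$ lie in a fixed finite set, and the curve is contracted by Lemma~\ref{limits}. If $Z_e=\emptyset$, then $u_0/z$ is constant on the curve. By \eqref{graded}, so is the nonzero product $B(x_+,x_-)/z^2$ of a section of $e$ and a section of $\Lambda/e^\perp$. This leaves finitely many points of $\overline X_h$, so there is no such curve. By \eqref{curves}, the image of all bad boundary points has dimension at most $D/(p-1)+1$.

Finally, let $Y$ be the closure in $\Gamma_h$ of the bad points of $X_h$, and let $Y_0=Y\setminus X_h$. Since $\cX$ is smooth, Proposition~\ref{product} shows that $G$ is smooth at all points of $X_h$ near an unobstructed boundary point. So $Y_0$ consists of bad boundary points. As $X_h$ is affine, \eqref{curves} applies again.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lisse}]
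By Lemmas~\ref{fibres} and~\ref{bad}, the bad points of $X_h$ form a set of dimension at most $D/2+4\leq D$. Hence $\dim X_h\leq D$ for every $h\in\cA^\circ$.

Pull the family back to a smooth curve mapping to $\cA^\circ$. Take vanishing cycles $R\Phi$ at a point over $h$, and let $\bar\eta$ be a geometric generic point of the curve. Let $j$ denote the inclusion of $\cX$ in $\overline\cX$ or in $\Gamma$. By Proposition~\ref{product}, $R\Phi(j_!\Ql)$ vanishes at every point of $\overline X_h$ that is not bad. The same holds on $\Gamma_h$, because $R\Phi$ commutes with pushforward along the finite map $\Gamma\to\overline\cX$. Now push forward along the proper map $\Gamma\to\cJ$. By Lemma~\ref{bad}, the complex
\[
\mathcal K=R\Phi\big(R(\varphi|_\cX)_!\Ql\big)
\]
on $\cJ_h$ has support of dimension at most $D/(p-1)+2$.

We use two facts about the perverse $t$-structure. Pushforward with compact support, along a map with fibres of dimension at most $r$, sends ${}^p\mathrm D^{\leq a}$ to ${}^p\mathrm D^{\leq a+r}$ \cite[4.2.4]{BBD}. Nearby cycles preserve ${}^p\mathrm D^{\leq a}$ \cite[4.4.2]{BBD}.

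By the first fact and Lemma~\ref{fibres}, $R(\varphi|_\cX)_!\Ql$ lies in ${}^p\mathrm D^{\leq D+2}$ on both the special and the generic fibre. By the second fact, $\mathcal K\in{}^p\mathrm D^{\leq D+2}$. Applying the first fact to the support of $\mathcal K$ gives $H^i(\cJ_h,\mathcal K)=0$ for $i>W-1$. The exact sequence
\[
H^{i-1}(\cJ_h,\mathcal K)\to H^i_c(X_h,\Ql)\to H^i_c(X_{\bar\eta},\Ql)\to H^i(\cJ_h,\mathcal K)
\]
now shows that, for $i>W$, the sheaf $\mathcal F=R^iG_!\Ql$ is lisse on every smooth curve mapping to $\cA^\circ$.

It follows that $\mathcal F$ has constant rank. It also follows that $\mathcal F\to\iota_*\iota^*\mathcal F$ is injective, where $\iota$ is the inclusion of a dense open set on which $\mathcal F$ is lisse. So all local monodromy of $\iota^*\mathcal F$ is trivial, and $\mathcal F=\iota_*\iota^*\mathcal F$ is lisse.
\end{proof}

\section{Main contribution to the counting function}\label{mainterm}
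We return to $\FF_q$. For $h\in\cA^\circ(\FF_q)$, let $\chi_h$ be the character of $C_h/\PP^1$, and define
\begin{equation}\label{zeta}
\sum_{j\geq0}c_j(h)T^j=(1-T^2)(1-qT^2)L(T,\chi_h)\prod_{v\in\Sigma}(1+\epsilon_vT^{\deg v})^{-1},\qquad
M(h)=\sum_{j\leq D-2}c_j(h)q^{D-j}.
\end{equation}

\begin{proposition}\label{variance}
We have
\[
\sum_{h\in\cA^\circ(\FF_q)}\big|\#X_h(\FF_q)-M(h)\big|^2\ll_n q^{n+D+2}.
\]
The same holds over every extension of $\FF_q$ of odd degree.
\end{proposition}
\begin{proof}
We use only Lemma~\ref{setup}(ii),(iii) and the anisotropy of $F$. These persist over extensions of odd degree, the last by Springer's theorem. So it suffices to treat $\FF_q$.

Fix a nontrivial character $\psi$ of $\FF_q$. For $\alpha\in H^0(\cN)^\vee$ put $S(\alpha)=\sum_{y\in H^0(\Lambda)}\psi(\alpha(G(y)))$, so that
\[
\#X_h(\FF_q)=q^{-n-1}\sum_\alpha S(\alpha)\psi(-\alpha(h)).
\]
Call $\alpha$ \emph{major} if it vanishes on $H^0(\cN(-r))$ for an effective divisor $r$ of degree at most $D-2$, and \emph{minor} otherwise. Since $2(D-2)\leq n$, a major $\alpha$ has a unique minimal $r$.

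\emph{Major arcs.} Let $\deg r\leq D-2$. The map $H^0(\Lambda)\to\Lambda|_r$ is surjective, so the $\alpha$ vanishing on $H^0(\cN(-r))$ contribute $q^D\rho(r)$, where
\[
\rho(r)=q^{-2\deg r}\,\#\{y\in\Lambda|_r:G(y)=h\}.
\]
By M\"obius inversion, the major $\alpha$ contribute $q^D\sum_{\deg r\leq D-2}(\mu*\rho)(r)$.

Let $h\in\cA^\circ(\FF_q)$ and put $T_v=T^{\deg v}$. Counting points modulo $v$ and applying Hensel's lemma, we find that the Euler factor of $\sum_r(\mu*\rho)(r)(qT)^{\deg r}$ is
\[
1+\chi_h(v)T_v,\qquad 1-T_v^2,\qquad 1-\epsilon_vT_v,\qquad 1
\]
at places of geometric type (I), (II), (III), (IV) respectively. We have $\chi_h(v)=0$ in (II) and (III), and $\chi_h(v)=\epsilon_v$ in (IV). So the Euler product is the series in \eqref{zeta}, and the major arcs contribute $M(h)$.

\emph{Minor arcs.} By differencing, $|S(\alpha)|^2$ is at most $q^{n+1+D}$ times the number of $y\in H^0(\Lambda)$ such that $\alpha$ vanishes on $B(y,H^0(\Lambda))$. By Parseval's identity, it suffices to show that there are $O_n(q^{n+2})$ such pairs $(\alpha,y)$ with $\alpha$ minor. The pairs with $y=0$ number at most $q^{n+1}$.

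For $y\neq0$, let $y^\perp$ and $\cN(-r_y)$ be the kernel and image of $B(y,\cdot):\Lambda\to\cN$. Then $\deg r_y\leq n$ and $\deg y^\perp=D-2+\deg r_y$. There are $q^{h^0(y^\perp)-D}$ functionals $\alpha$ paired with $y$. Call $y$ \emph{regular} if $H^1(y^\perp)=0$. In that case these $\alpha$ are the $q^{\deg r_y}$ functionals vanishing on $H^0(\cN(-r_y))$, and they are all major unless $\deg r_y\geq D-1$. We claim that
\begin{equation}\label{regular}
\sum_{y\neq0,\ \deg r_y\geq D-1}q^{\deg r_y}\ll_n q^{n+2}.
\end{equation}

Fix a divisor $r$ of degree $j\geq D-1$, and let $i$ be the degree of its greatest common divisor with the divisor of $\det F$ on $\Lambda$. There are $O_n(q^{j-i})$ divisors $r$ with given $i$ and $j$. By Lemma~\ref{setup}(ii), the subsheaf $\Lambda^r=\{y:B(y,\Lambda)\subset\cN(-r)\}$ has colength $3j-i$, and on it $F$ takes values in a line bundle of degree $n-2j+i$.

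If $H^1(\Lambda^r)=0$, then $h^0(\Lambda^r)=n+1+D-3j+i\leq n-2j+i+2$. Otherwise at most two summands of $\Lambda^r$ have sections, and by anisotropy each has degree at most $(n-2j+i)/2$. In either case $\Lambda^r$ has at most $q^{n-2j+i+2}$ nonzero sections. Multiplying by $q^{j}\cdot q^{j-i}$ and summing over $i,j$ gives \eqref{regular}.

Now suppose that $y$ is not regular. Then $y^\perp$ has a summand of degree at most $-2$. So all its sections lie in the other summand, which has degree at least $D+\deg r_y$. Every nonzero section $y'$ of $y^\perp$ therefore has $\deg r_{y'}\geq D+\deg r_y$. Such a $y'$ is regular, since otherwise the same inequality would hold with $y$ and $y'$ exchanged. Counting orthogonal pairs $(y,y')$ in both orders, we get
\[
\sum_{y\text{ not regular}}q^{h^0(y^\perp)-D}\leq2\sum_{y'\text{ regular},\ \deg r_{y'}\geq D}q^{h^0(y'^\perp)-D}\ll_n q^{n+2}
\]
by \eqref{regular}.
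\end{proof}

\section{Proof of the main theorem}\label{finalproof}
We use Deligne's results \cite[3.3.1, 3.4.1]{Del}. The sheaf $R^iG_!\Ql$ is mixed of weights at most $i$. A mixed lisse sheaf has a weight filtration by lisse subsheaves. A pure lisse sheaf on a smooth variety is geometrically semisimple. For a virtual sheaf $\cV$, write $t_{\cV,s}$ for its trace function over $\FF_{q^s}$.

\begin{lemma}\label{weights}
Let $\cV$ be a formal difference of mixed lisse sheaves on $\cA^\circ$, and let $\cV_j$ be its part of weight $j$. Suppose that $\sum_h|t_{\cV,s}(h)|^2\ll q^{s(n+1+W)}$ for odd $s$. Then $t_{\cV_j,s}=0$ for all $j>W$ and all odd $s$.
\end{lemma}
\begin{proof}
Suppose not, and take the largest $j>W$ such that $t_{\cV_j,s_0}\neq0$ for some odd $s_0$. Then
\[
q^{-s(n+1+j)}\sum_h|t_{\cV_j,s}(h)|^2\to0
\]
as $s\to\infty$ through odd values. By the trace formula and Deligne's bound, the left side is $\Pi(s)+o(1)$. Here $\Pi(s)$ is the trace of the $s$th power of Frobenius on the geometric invariants of $\cV_j\otimes\cV_j^\vee$.

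The function $\Pi(s)$ is a finite sum of terms $\pm\beta^s$ with $|\beta|=1$. There are arbitrarily large even $s'$ for which every $\beta^{s'}$ is arbitrarily close to $1$. Taking $s=s_0+s'$ gives $\Pi(s_0)=0$.

Now decompose $\cV_j$ into geometrically isotypic parts. Those not fixed by the Frobenius of $\FF_{q^{s_0}}$ contribute nothing to the trace function over that field. For the others, extend the irreducible constituent $\rho$ to a Weil sheaf of weight $j$ over $\FF_{q^{s_0}}$, and let $a_\rho$ be the trace of Frobenius on its virtual multiplicity space. Then $t_{\cV_j,s_0}=\sum_\rho a_\rho t_{\rho,s_0}$, while $\Pi(s_0)=\sum_\rho|a_\rho|^2$ by Schur's lemma. So $t_{\cV_j,s_0}=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
We first write $M$ as a trace function. The polynomial $L(T,\chi_h)$ is $\det(1-T\,\mathrm{Fr})$ on $H^1(C_h)$, and these groups form a lisse sheaf of rank $n+m-2$ on $\cA^\circ$. For $v\in\Sigma$, take the character of the Galois group of the residue field that sends Frobenius to $-\epsilon_v$, and induce it to $\FF_q$. Let $\mathcal E$ be the sum of these representations. Then $\prod_{v\in\Sigma}(1+\epsilon_vT^{\deg v})$ is $\det(1-T\,\mathrm{Fr})$ on $\mathcal E$, and this remains true over extensions of odd degree.

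Expand \eqref{zeta} in exterior powers of $H^1(C_h)$ and symmetric powers of $\mathcal E$. We obtain a virtual mixed lisse sheaf $\mathcal M$ whose trace function is $M$ over every extension of odd degree. The ranks of its terms sum to at most
\[
4\cdot2^{n+m-2}\binom{m+D-2}{D-2}\leq2^{n+2m+D-2}\leq8^n .
\]

By Katz \cite[Theorem 12]{Katz}, the compactly supported Betti numbers of a subscheme of $\mathbb A^N$ defined by $r$ equations of degree at most two have sum at most $3\cdot4^{N+r}$. For $X_h$ this bound is $3\cdot4^{2n+2+D}\ll32^n$.

By Proposition~\ref{lisse},
\[
\cV=\sum_{i>W}(-1)^iR^iG_!\Ql-\mathcal M
\]
is a virtual lisse sheaf on $\cA^\circ$. For odd $s$, the trace formula gives
\begin{equation}\label{trace}
\#X_h(\FF_{q^s})-M(h)=t_{\cV,s}(h)+O(32^nq^{sW/2}).
\end{equation}
Since $D+1\leq W$, Proposition~\ref{variance} and \eqref{trace} verify the hypothesis of Lemma~\ref{weights}. So only Frobenius eigenvalues of weight at most $W$ contribute to $t_{\cV,1}(0)$. There are $O(32^n)$ of them. Hence
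\[
\#X_0(\FF_q)=M(0)+O(32^nq^{W/2}),
\]
with an absolute constant.

It remains to complete the sum defining $M(0)$. For $h=0$, the series in \eqref{zeta} has the value $\fS$ at $T=1/q$. By Weil's theorem, on the circle $|T|=q^{-1/2}$ it is bounded by $4\cdot2^{n+m-2}\cdot3^m\leq12^n$. So $|c_j(0)|\leq12^nq^{j/2}$, and
\[
M(0)=\fS q^D+O(12^nq^{(D+1)/2}).
\]
Summing over the $2^\omega$ cosets of Lemma~\ref{setup} and using $n+\omega\leq\deg f$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{strong}]
The hypothesis gives $\deg f-4\deg g-\deg\Delta\geq\frac\varepsilon2\deg f+20$, so $D\geq\frac\varepsilon4\deg f+11$. By Weil's theorem,
\[
\fS\gg(1-q^{-1/2})^{n+m}(1+q^{-1})^{-m}\geq8^{-\deg f}.
\]
Since $p/(2p-2)\leq3/4$, the ratio of the error term to the main term in Theorem~\ref{mainthm} is
\[
\ll256^{\deg f}q^{-D/4+5/2}\leq\big(256\,q^{-\varepsilon/16}\big)^{\deg f}.
\]
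If $q^\varepsilon$ exceeds a suitable absolute constant, this ratio is at most $|f|^{-\varepsilon/32}<1$. So \eqref{maineq} has a solution.
\end{proof}

\end{document}
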